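\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\OO}{\widetilde{O}}
\title{Connectivity of Embedded Planar Graphs\\ in Optimal Parallel Time and Nearly Logarithmic Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study connected components and minimum spanning forests of planar graphs that come with a straight-line drawing. In the \emph{massively parallel computation} (MPC) model with $\cS=n^\delta$ words per machine, Chang and Zheng [SODA 2024] solved both problems within a round bound that is independent of $n$ but exponential in $1/\delta$. We show that $O(\log_{\cS}n)$ rounds suffice, with near-linear total memory, for every $\cS$ above a fixed power of $\log n$. This is unconditionally optimal.

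The same algorithm passes two much older barriers. It gives polynomial-size circuits of (i) depth $O(\log n/\log\log n)$ with unbounded fan-in, which is again optimal, and (ii) depth $O(\log n\log\log n)$ with fan-in two. To our knowledge the best previous bounds were those for general graphs, $O(\log n)$ and $O(\log^2 n)$, even for deciding whether two cells of a maze are connected.

Our main technique is a procedure that turns a hierarchical decomposition of a planar graph into a decomposition of a smaller equivalent graph. It works from the root down and looks only a constant number of levels ahead, so all phases of the compression can run at once as a pipeline.
\end{abstract}

\section{Introduction}

In the \emph{massively parallel computation} (MPC) model~\cite{KSV10}, the input is spread over machines that each hold $O(\cS)$ words of $O(\log n)$ bits. In one round a machine computes locally and then sends and receives $O(\cS)$ words. An algorithm is \emph{fully scalable} if it works with $\cS=n^\delta$ for every constant $\delta>0$. Sorting takes $\Theta(\log_{\cS}n)$ rounds~\cite{GSZ11,RVW18}. Connectivity is believed to be much harder: according to the \emph{1-vs-2-cycles conjecture}, telling one cycle from two takes $\Omega(\log n)$ rounds when $\cS=n^{1-\Omega(1)}$.

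Holm and T\v{e}tek~\cite{HT23} found that a planar drawing of the input removes this obstacle. They computed connected components and minimum spanning forests in $O(1)$ rounds for $\cS=n^{2/3+\Omega(1)}$. Chang and Zheng~\cite{CZ24} made these algorithms fully scalable. Their recursion has $\Theta(1/\delta)$ levels and makes two consecutive calls at each level, which gives a bound of $2^{O(1/\delta)}$ rounds.

The same problem has a long history in complexity theory. Minsky and Papert~\cite{MP69} studied the connectivity of pictures, and Blum and Kozen~\cite{BK78} showed how to search a maze in logarithmic space. Allender, Barrington, Chakraborty, Datta, and Roy~\cite{ABCDR09} singled out undirected grid graph reachability as a natural problem that is hard for $\mathsf{NC}^1$ but is not known to be hard for $\mathsf L$. Yet for circuits and PRAMs we know of no asymptotic gain in depth from having the drawing. This leads to the following question.

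\begin{center}
\emph{How much parallel time does a planar drawing save, and does it still help\\ when the machines are as small as single gates?}
\end{center}

For connectivity we answer this question up to a constant factor in the MPC model and for unbounded fan-in circuits, and up to a factor of $\log\log n$ for circuits of fan-in two.

\subsection{Our contributions}

An \emph{embedded planar graph} is a straight-line drawing without crossings, with $O(\log n)$-bit integer coordinates and edge weights. Computing its components means labeling the vertices so that two labels agree exactly when the vertices are connected. We abbreviate minimum spanning forest to MSF, and $\OO$ hides factors polylogarithmic in $n$.

\begin{table}[ht]
\centering\small
\begin{tabular}{llll}
Measure & Previous & This work & Lower bound\\\hline
MPC rounds, $\cS=n^\delta$ & $2^{O(1/\delta)}$~\cite{CZ24} & $O(1/\delta)$ & $\Omega(1/\delta)$\\
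MPC rounds, $\cS=\log^c n$ & $O(\log n)$ & $O(\log n/\log\log n)$ & $\Omega(\log n/\log\log n)$\\
Depth, unbounded fan-in & $O(\log n)$ & $O(\log n/\log\log n)$ & $\Omega(\log n/\log\log n)$\\
Depth, fan-in two & $O(\log^2 n)$ & $O(\log n\log\log n)$ & $\Omega(\log n)$\\\hline
\end{tabular}
\caption{Components and MSF of embedded planar graphs. All circuits have polynomial size. Previous bounds without a citation are the standard bounds for general graphs.}
\end{table}

\begin{theorem}[Optimal MPC algorithm]\label{thm:mpc}
There is a constant $c$ such that, for $\log^c n\le\cS\le n$, the components and the MSF of an embedded planar graph with $n$ vertices can be computed in $O(\log_{\cS}n)$ rounds with $\OO(n)$ total memory, with high probability. With polynomial total memory the algorithm is deterministic.
\end{theorem}

The round bound cannot be improved, however many machines are available. The ends of a path stay connected only if all of its edges are present, and computing this AND takes $\Omega(\log_{\cS}n)$ rounds~\cite{RVW18}. The price relative to~\cite{CZ24}, whose algorithm is deterministic with linear memory, is randomization and a polylogarithmic factor in memory.

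\paragraph{Circuits.} Our main result is that the saving survives all the way down to Boolean gates.

\begin{theorem}[Nearly logarithmic depth]\label{thm:nc}
The components and the MSF of an embedded planar graph can be computed by circuits of fan-in two, polynomial size, and depth $O(\log n\log\log n)$.
\end{theorem}

\begin{theorem}[Optimal parallel time]\label{thm:ac}
The components and the MSF of an embedded planar graph can be computed by unbounded fan-in AND/OR/NOT circuits of polynomial size and depth $O(\log n/\log\log n)$.
\end{theorem}

Both circuit families can be generated in polynomial time. A CRCW PRAM with one processor per wire evaluates the second in time $O(\log n/\log\log n)$. Parity reduces to connectivity in a grid~\cite{MP69,ABCDR09}, so this is optimal for polynomial-size circuits~\cite{Has86} and for PRAMs with polynomially many processors~\cite{BH89}.

Subgraphs of a grid and positions in the game of Hex are embedded planar graphs, which gives the following.

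\begin{corollary}[Mazes and Hex]
Undirected grid graph reachability and the winner of a completed Hex position have Boolean formulas of size $n^{O(\log\log n)}$. Neither problem is hard for $\mathsf L$ under $\mathsf{AC}^0$ reductions unless all of $\mathsf L$ has circuits of depth $O(\log n\log\log n)$.
\end{corollary}

\paragraph{Euclidean MST.} The Euclidean minimum spanning tree of a planar point set lies in its Delaunay triangulation, which can be found in $O(\log_{\cS}n)$ rounds~\cite{Goo97,GSZ11}. It also lies in the Gabriel graph, a plane graph that a circuit of depth $O(\log n)$ finds by testing all triples of points.

\begin{corollary}[Euclidean MST]
The bounds of Theorems~\ref{thm:mpc}, \ref{thm:nc}, and~\ref{thm:ac} hold for the exact Euclidean minimum spanning tree of $n$ points in the plane with $O(\log n)$-bit coordinates.
\end{corollary}

\subsection{Technical overview}

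\paragraph{Technical barriers.} The basic step in~\cite{HT23,CZ24}, which goes back to separator-based sparsification~\cite{EGIS96}, cuts the graph into pieces with small boundaries and replaces each piece by a small forest. With pieces of size $\cS^{\Theta(1)}$, about $h=\log_{\cS}n$ such phases are needed. Each phase needs a new partition, because the old boundaries are no longer small compared with what remains of the pieces. Finding it by sampling and sorting costs $\Omega(h)$ rounds, so running the phases one after another costs $\Omega(h^2)$. For gates of fan-in two, this is the familiar $\log^2 n$.

\paragraph{Overview of the algorithm.} We represent the graph by a \emph{hierarchy}, a tree of nested regions with polylogarithmic fan-out. A node records only how the boundaries of its children are glued together. Very many edges may cross these boundaries, but by planarity they form few parallel bundles, so the record is short.

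One phase reads a hierarchy from the root down and writes another that is one level shorter. It maintains \emph{groups}, which are regions that each contain polylogarithmically many old regions. In one step, a group replaces its old regions by their children and is cut into smaller groups by a planar separator. Groups that reach the leaves are compressed.

The key point is that compression changes nothing on the boundary of a group. A level of the new hierarchy is therefore final as soon as it is written, long before the compression beneath it takes place. The next phase can follow seven steps behind, and all phases together take a number of steps linear in the height.

\paragraph{From the pipeline to circuits.} The process acts on a single tree, and information travels only a constant number of levels per step. Thus $w$ steps can be simulated separately on subtrees of height $O(w)$. In MPC we choose $w$ so that such a subtree fits in a machine. In a circuit, following a pointer costs depth logarithmic in the number of possible targets. Recursing on $w$ ensures that most pointers are followed inside small subtrees.

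\subsection{Additional related work}

For general graphs, connectivity takes $O(\log n)$ time on a CRCW PRAM~\cite{SV82}, and monotone circuits for it need depth $\Omega(\log^2 n)$~\cite{KW90}. Directed planar reachability takes $O(\log n)$ time on a CREW PRAM~\cite{ACDM19}. In MPC, Andoni, Nikolov, Onak, and Yaroslavtsev~\cite{ANOY14} approximate the Euclidean MST in fixed dimension in $(\log_{\cS}n)^{O(1)}$ rounds. See~\cite{GWZ25,OS26} for later constant-round algorithms on grids and metric spaces.

Several of our ingredients are classical. Pipelining operations on a tree is the idea behind parallel 2-3 trees~\cite{PVW83} and Cole's merge sort~\cite{Col88}. Encoding parallel curves by pairs of intervals is standard in computational topology~\cite{AHT06}. Our separators use breadth-first levels and fundamental cycles, following Lipton and Tarjan~\cite{LT79} and Miller~\cite{Mil86}. Our initial decomposition uses Preparata's trapezoids~\cite{Pre81}.

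\subsection{Roadmap}

Section~\ref{sec:prelim} introduces diagrams, our encoding of regions, and Section~\ref{sec:sep} shows how to split them. Section~\ref{sec:hier} builds the first hierarchy and describes one phase. Section~\ref{sec:alg} pipelines the phases and proves the three theorems. Section~\ref{sec:open} lists open questions.

\section{Preliminaries}\label{sec:prelim}

We assume that $n$ is large, and we break ties between edge weights by edge identifiers. Throughout, $L=\lceil\log_2 n\rceil$ and $B$ is the least power of two with $B\ge L^{10}$.

\paragraph{Parallel primitives.} The \emph{primitives} are sorting, prefix sums, and multi-search (locating many queries in a sorted list by comparisons). On $\OO(n)$ items they take $O(\log_{\cS}n)$ rounds and $\OO(n)$ memory with high probability~\cite{Goo97,GSZ11}. They can also be done by comparing all pairs and summing. This takes $O(\log_{\cS}n)$ deterministic rounds with polynomial memory, or depth $O(\log n)$ with fan-in two. Circuits of the latter kind can be simulated in polynomial size and depth $O(\log n/\log\log n)$ with unbounded fan-in~\cite{CSV84}.

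\paragraph{Local computation.} Call a function \emph{simple} if it is computable in logarithmic space with an oracle for directed reachability. Simple functions are closed under composition. They include arithmetic, sorting, tree traversal, face tracing, and breadth-first distances. They also include the MSF, since an edge belongs to it exactly when lighter edges do not connect its ends. We use the following standard fact.

\begin{lemma}\label{lem:simple}
On inputs of $L^{O(1)}$ bits, a simple function has circuits of fan-in two, size $L^{O(1)}$, and depth $O(\log^2L)$. It also has unbounded fan-in circuits of size $n^{O(1)}$ and depth $O(1)$.
\end{lemma}
\begin{proof}
By~\cite{Imm88,Sze88}, each output bit is a reachability question in a graph with $L^{O(1)}$ vertices, each of whose edges depends on at most one input bit. Repeated squaring gives the first claim. For the second, as in~\cite{Nep70}, testing all walks of length at most $\sqrt L$ takes depth two and size $L^{O(\sqrt L)}\le n$. Repeating this $O(1)$ times covers all lengths.
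\end{proof}

\paragraph{Diagrams.} A diagram describes a region of a plane graph in which the contents of some subregions are hidden.

A \emph{ring} is a cyclically ordered set of points, possibly empty. A \emph{diagram} $\Gamma$ consists of disjoint rings and a perfect matching on their points, whose pairs are called \emph{wires}. At least one ring is \emph{outer}. The remaining rings are \emph{inner}, and are partitioned into nonempty sets called \emph{sockets}. We require that $\Gamma$ can be drawn on the oriented sphere as follows.
\begin{itemize}
\item Each outer ring bounds a disc, called a \emph{hole}. Each socket is a connected region whose boundary circles are its rings. The holes and sockets are pairwise disjoint.
\item The points of a ring appear in order when we walk with the hole on the right or the socket on the left.
\item The wires are disjoint curves that touch holes and sockets only at their ends.
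\end{itemize}
Only the combinatorial data is stored, and not the drawing.

The points on outer rings are \emph{terminals}, and $b(\Gamma)$ is their number. A diagram is \emph{loopless} if no wire has both ends on the same socket. It is \emph{proper} if, in addition, no wire joins two terminals. A \emph{hairpin} is a wire that joins cyclically consecutive points of one ring. Proper diagrams have no hairpins.

\paragraph{Bundles.} The \emph{ring graph} of $\Gamma$ has the rings as vertices and the wires as edges. The cyclic orders give each of its components a plane embedding. Number the points of every ring consecutively. Two wires are \emph{parallel} if they bound a two-sided face of their component and both corners of this face lie between consecutive numbers. A \emph{bundle} is a sequence of distinct wires, each parallel to the next. Its ends form two intervals, so $O(1)$ integers describe it. We store the wires of a diagram as a list of maximal bundles.

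\begin{lemma}\label{lem:size}
A diagram with $r$ rings and $u$ hairpins has $O(r+u)$ maximal bundles.
\end{lemma}
\begin{proof}
In each component, collapse two-sided faces until none is left or only one edge remains. Every one-sided face is bounded by a hairpin, so there are at most $2u$ of them. By Euler's formula, $O(r+u)$ edges remain. Breaking the corresponding classes of wires where the numbering of a ring starts adds at most $r$ bundles.
\end{proof}

\paragraph{Substitution.} Suppose that the outer rings of $\Gamma'$ are copies of the rings of a socket $Z$ of $\Gamma$. To \emph{substitute} $\Gamma'$ for $Z$, identify the copies, concatenate the wires that meet there, and forget these rings and any closed curves. The result is a diagram, because $Z$ is homeomorphic to the complement of the holes of $\Gamma'$ by a map that respects the orientation and the points. The order in which several substitutions are made does not matter.

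Substituting proper diagrams into a loopless diagram gives a loopless diagram with the same hairpins. Each new wire then consists of at most three old ones, so the new bundles are found by intersecting intervals and merging. This is a simple computation on the stored lists.

\section{Separators for diagrams}\label{sec:sep}

We need to cut a diagram into many connected regions with one simple computation. We use a spanning tree all of whose fundamental cycles are short.

\begin{lemma}[Short fundamental cycles]\label{lem:tree}
A connected plane multigraph with $N$ vertices in which every face has three sides has a spanning tree whose fundamental cycles all have $O(\sqrt N)$ edges. Finding it is simple.
\end{lemma}
\begin{proof}
The \emph{level} of a vertex is its distance from a fixed root. We first show that if two vertices $x,y$ of level $\ell$ are connected within levels $\ge\ell$, then they are connected within level $\ell$.

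Suppose not. Let $A$ be the component of $x$ in level $\ell$, and let $F$ be the set of edges between $A$ and level $\ell-1$. A face with a side in $F$ has all its corners in $A$ or in level $\ell-1$, so it has exactly two sides in $F$. Face boundaries generate the cycle space, so every closed walk uses $F$ an even number of times. Now take a shortest path from the root to $x$, continue to $y$ within levels $\ge\ell$, and return along a shortest path. This walk uses $F$ once, a contradiction.

Let $k=\lceil\sqrt N\rceil$. The levels in some residue class modulo $k$ contain at most $k$ vertices in total. Call these levels and level $0$ \emph{thin}, and choose a spanning forest of each thin level. Join one vertex of each of these trees (except the root), and each vertex of every other level, to a neighbor in the preceding level. This gives a spanning tree.

For an edge $uv$, let $\ell$ be the largest thin level that is at most the levels of both $u$ and $v$. The tree paths from $u$ and $v$ toward the root reach level $\ell$ after at most $k$ changes of level each. By the claim above, they arrive in the same tree of that level. Hence the fundamental cycle of $uv$ has at most $2k+1$ edges outside the forests, and the forests have at most $k$ edges in total.
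\end{proof}

When the sockets of $\Gamma$ have nonnegative weights, we let $\omega(\Gamma)$ be $b(\Gamma)$ plus the sum of these weights.

\begin{lemma}[Splitting Lemma]\label{lem:split}
Let $\Gamma$ be a loopless diagram in which each socket has at most $H$ rings, at most $\mu$ points, and weight at most $\mu$, where $H$ and $\mu$ are positive integers. Suppose that $b(\Gamma)/\mu$ and the numbers of rings and of hairpins are all at most $N$. For every $U>0$ there are a proper diagram $P$ and loopless diagrams $\Gamma_1,\dots,\Gamma_q$ such that substituting the $\Gamma_i$ for the sockets of $P$ gives $\Gamma$, and:
\begin{enumerate}
\item[(a)] $q=O(H(1+\omega(\Gamma)/U))$;
\item[(b)] $\omega(\Gamma_i)\le U/2+O(\mu\sqrt N)$ for each $i$, and $\sum_i\omega(\Gamma_i)\le\omega(\Gamma)+O(q\mu\sqrt N)$;
\item[(c)] if $\Gamma$ has $r$ outer rings, then each $\Gamma_i$ has at most $\max\{H,r+6\}$;
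\item[(d)] each $\Gamma_i$ has at most $O(\sqrt N)$ more hairpins than $\Gamma$.
\end{enumerate}
With $N$ given in unary, computing $P$ and the $\Gamma_i$ is simple.
\end{lemma}
\begin{proof}
We choose a drawing, cover it by tiles that form a tree, and partition this tree.

\emph{The drawing.} Break the bundles into bundles of at most $\mu$ wires. Only bundles between terminals can be wider than $\mu$, so by Lemma~\ref{lem:size} we get $O(N)$ bundles. Treat each as a single edge of the ring graph.

Form the bipartite multigraph on the sockets and the components of the ring graph that has one edge for each inner ring. It is a forest, because in a drawing every inner ring is a closed curve that no wire crosses. Make it a tree by adding dummy edges between rings of different trees, and give each isolated ring a dummy loop. Dummy edges carry no wires. In each face of each component, add a vertex joined by dummy edges to all corners of the face. All faces now have three sides, and we call them triangles.

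Draw each component on its own sphere, with vertices thickened into discs and edges into ribbons. The wires of a bundle run lengthwise in its ribbon. For each socket, remove the discs of its rings and glue in a sphere with that many discs removed. Since the bipartite graph is a tree, the result is a drawing of $\Gamma$ on one sphere.

\emph{The tiles.} Attach each ribbon, and the disc of each added vertex, to one incident triangle. A \emph{tile} is a socket, or a triangle together with its attachments. The tiles cover the sphere outside the holes. The weight of a triangle tile is the number of terminals at the ends of its ribbons. At most one of these ribbons carries wires, so the weight is at most $2\mu$. The tile weights sum to $\omega(\Gamma)$.

Apply Lemma~\ref{lem:tree} to each component. The duals of the non-tree edges form a spanning tree on its triangles. For each inner ring, also link its socket to one triangle that has a corner at the ring. Together these links form a tree $D$ on all tiles, and linked tiles share a boundary arc. Triangles have degree at most $6$ in $D$, and sockets have degree at most $H$.

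Deleting one link divides the tiles into two classes. We claim that
\begin{quote}
$(*)$ the common boundary of the two classes is crossed by wires $O(\mu\sqrt N)$ times and contains $O(\sqrt N)$ long sides of ribbons.
\end{quote}
If the link belongs to an inner ring, the common boundary is that ring. Otherwise the link is dual to a non-tree edge with fundamental cycle $C$, and the triangles of that component are divided into those inside and those outside $C$. Every other component lies in one class together with its sockets. All tiles around a vertex or edge not on $C$ also lie in one class. Since wires pass between tiles only at inner rings, there are at most $\mu|C|$ crossings and at most $2|C|$ long sides. This proves $(*)$.

\emph{The partition.} Root $D$ and list its nodes in preorder. Mark the root and each node at which the running total of weights reaches or passes a new multiple of $U/4$. Then mark all lowest common ancestors of marked nodes. There are $O(1+\omega(\Gamma)/U)$ marked nodes. Delete all links at marked nodes, and call the remaining subtrees \emph{pieces}. This gives (a).

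An unmarked piece is incident to at most two deleted links, one above it and one below it. It therefore consists of at most two preorder intervals without marks, and has weight at most $U/2$. A marked piece is a single tile.

The sockets, discs, ribbons, and triangles of the drawing meet at most three at a point. Hence the union of the tiles of a piece is a connected surface with boundary. Let $\Gamma_i$ be the part of the drawing in the $i$th surface, with its boundary circles as outer rings and its sockets shrunk slightly. Let $P$ have these surfaces, shrunk slightly, as its sockets. Every wire of $P$ joins a piece to a different piece or to a terminal, so $P$ is proper. The $\Gamma_i$ are loopless, and substituting them into $P$ restores $\Gamma$.

A piece that is a single socket has at most $\mu$ terminals, at most $H$ outer rings, and no hairpins. Every other piece is incident to at most six deleted links. By $(*)$ it has $O(\mu\sqrt N)$ new terminals, which proves (b). Its complement is the union of the $r$ holes and one connected surface beyond each of those links. So it has at most $r+6$ boundary circles, which proves (c).

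For (d), note that the boundary of such a piece consists of arcs of discs and, by $(*)$, $O(\sqrt N)$ long sides of ribbons. If no long side lies between two consecutive terminals of $\Gamma_i$, then they come from consecutive points of one ring of $\Gamma$. A wire that joins them was thus already a hairpin of $\Gamma$.

Finally, the new rings are found by tracing boundaries, and their points are numbered by summing the widths of ribbons. Every step above is simple.
\end{proof}

\section{Hierarchies}\label{sec:hier}

A \emph{vertex} of a diagram is a socket with one ring and at most three points. It carries an identifier, and each of its points carries the weight and identifier of an edge.

\begin{definition}[Hierarchy]\label{def:hier}
A \emph{hierarchy of height $h$} is a rooted tree whose root has \emph{rank} $h$, in which the children of a node of rank $t$ have rank $t-1$, and whose leaves all have rank $2$. Each node $v$ has a diagram $\Gamma_v$ and a \emph{mass} $m(v)$, subject to these conditions.
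\begin{enumerate}
\item If $v$ is not a leaf, then $\Gamma_v$ is proper and has one socket for each child. The rings of this socket are copies of the outer rings of the child.
\item The sockets of a leaf are vertices, and there are at most $B^2$ of them.
\item The root has exactly one outer ring, and this ring is empty.
\item If $v$ has rank $t$, then $B^{t-1}\le m(v)\le B^t$ and $b(\Gamma_v)\le m(v)$. The masses of the children of $v$ sum to at most $m(v)$.
\end{enumerate}
Performing all substitutions gives a diagram whose vertices and wires form a weighted graph. We say that the hierarchy \emph{represents} this graph.
\end{definition}

A node has at most $B^2$ children. Its boundary may be as large as its mass, so no separators are needed to build a hierarchy.

\subsection{Drawing the input as a hierarchy}

\begin{lemma}[Two-page drawing]\label{lem:book}
From an embedded planar graph $G$, $O(1)$ primitives compute a graph $G_0$ with $O(n\log n)$ vertices and maximum degree three, obtained by replacing vertices by paths and subdividing edges. They also compute a crossing-free drawing of $G_0$ in which the vertices lie on a horizontal line and each edge is a semicircle above or below it.
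\end{lemma}
\begin{proof}
We may assume that $n$ is a power of two and, after a shear, that the $x$-coordinates are distinct. Draw vertical \emph{walls} that form $n$ unit \emph{slabs} with one vertex inside each. Combine these into larger slabs along a complete binary tree. An edge \emph{spans} a slab if it crosses both of its walls.

Cut each edge into two \emph{stubs}, its parts in the unit slabs of its endpoints, and $O(\log n)$ \emph{fragments}, its parts in the maximal slabs that it spans. Call the cut points \emph{joints}. The graph $G_0$ has a vertex for each stub, fragment, and joint, and these are linked in their order along each edge. The stubs at a vertex of $G$ are linked in a path that replaces the vertex. Isolated vertices are kept.

The edges that span a slab cut it into trapezoids, and a \emph{cell} is such a trapezoid that contains a vertex. The middle wall divides a cell of a non-unit slab into two halves. The part of $G$ in each half is a vertical \emph{stack} of cells and fragments of the child slab.

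We lay out every cell, fragment, and stack on an interval of the line with the following invariant. The edges that cross its left wall end in upward rays, and those that cross its right wall end in downward rays. No semicircle crosses a ray. The bottom-to-top order on each wall is the left-to-right order of the rays.
\begin{itemize}
\item A fragment becomes one point with both rays.
\item A cell of a unit slab becomes the path of its stubs: first the left stubs and then the right stubs, each from bottom to top and each with its ray.
\item A stack becomes the concatenation of its members from bottom to top.
\item For a larger cell, let $z_1,\dots,z_k$ be the joints on its middle wall from bottom to top. Place the left stack, then $z_k,\dots,z_1$, and then the right stack. Replace the $i$th downward ray of the left stack by a lower semicircle to $z_i$, and the $i$th upward ray of the right stack by an upper semicircle to $z_i$.
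\end{itemize}
In the last case the new semicircles on each side are nested, and they cross no old semicircle or remaining ray. The single cell of the largest slab gives the drawing.

To compute the order, sort the fragments of each slab vertically, and use one multi-search to locate each vertex among the fragments of each slab that contains it. This gives the relative order of the members of every stack. Every cell that meets an edge contains an endpoint of that edge. So each vertex of $G_0$ can obtain, from such an endpoint, its sequence of $O(\log n)$ positions in the recursion. One lexicographic sort finishes the construction.
\end{proof}

One part of each subdivided edge keeps the original weight. All other edges of $G_0$ get distinct weights below the original ones. These edges form a forest, so they all lie in the MSF, and contracting them gives back $G$. It thus suffices to solve our problems on $G_0$.

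\begin{lemma}[Initial hierarchy]\label{lem:init}
With $O(1)$ primitives we can compute a hierarchy $T_0$ that represents $G_0$ plus isolated vertices, in which every diagram has one outer ring. Its height $h_0$ satisfies $B^{h_0}=\OO(n)$, and hence $h_0=\Theta(L/\log L)$.
\end{lemma}
\begin{proof}
Pad the line with isolated vertices until it has $B^{h_0}/4$ vertices, with $h_0$ as small as possible. Cut it into consecutive intervals of $B^t/4$ vertices to get the nodes of rank $t$, and give them mass $B^t$.

For an interval $I$, take the union of its segment of the line and the half-discs bounded by edges with both ends in $I$. A thin neighborhood of this set is a disc. Its boundary is crossed once by each edge with exactly one end in $I$, and by no other edge. If the thickness increases with the rank, then these discs are nested or disjoint just as the intervals are. The diagram of a node is the part of the drawing in its disc, with the discs of its children (or, at a leaf, the vertices) as sockets. All conditions of Definition~\ref{def:hier} hold.

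The order of the crossings around a disc is determined by the endpoints and sides of the semicircles. So we can number the points and merge the wires into bundles by sorting the $\OO(n)$ pairs that consist of an edge and an interval that it leaves.
\end{proof}

\subsection{Shrinking a hierarchy}

We first recall the standard way to compress a piece of a graph for the MSF problem; compare~\cite{EGIS96,HT23,CZ24}.

\begin{lemma}[Compression]\label{lem:kernel}
Let $\Gamma$ be a diagram whose sockets are vertices, and suppose that it is part of a graph $G$. We can replace it by a loopless diagram with the same outer rings and at most $2b(\Gamma)$ of the same vertices, and report a set of edges, so that the resulting graph $G'$ has these properties.
\begin{itemize}
\item The MSF of $G$ consists of the reported edges and the MSF of $G'$.
\item Surviving vertices are connected in $G'$ exactly when they are connected in $G$.
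\item Each removed vertex gets a pointer to a surviving vertex of $\Gamma$ in its component, unless its whole component is removed, in which case it gets a component label.
\end{itemize}
If the wires are listed individually, the computation is simple.
\end{lemma}
\begin{proof}
Call a vertex \emph{pinned} if a wire joins it to a terminal. Let $F$ be the MSF of the wires that join two vertices. Delete the other such wires, as each is the heaviest edge of a cycle.

An edge of $F$ that lies on no path of $F$ between pinned vertices is now a bridge of the whole graph. Report and delete these edges, and delete the unpinned vertices that are left isolated. Next, consider each maximal path whose inner vertices are unpinned and of degree two. A cycle through one of its edges uses all of them, so only the heaviest can be missing from the MSF. Report the others, and replace the path by its heaviest edge, drawn along the path.

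At most $b(\Gamma)$ vertices are pinned. Every other remaining vertex has degree three in a forest, so at most $2b(\Gamma)$ vertices remain. A removed vertex points to a pinned vertex of its tree in $F$. If there is none, then the tree is a whole component, and its least identifier serves as the label.
\end{proof}

Let $T$ be a hierarchy of height $h\ge 8$. For $7\le t<h$, a \emph{group of rank $t$} is a loopless diagram $\Gamma$ whose sockets are nodes of $T$ of rank $t-5$, and for which
\[
\omega(\Gamma)=b(\Gamma)+\sum_{\text{sockets }v}m(v)/B^2\ \le\ B^t/6 .
\]
A \emph{phase} builds a new tree $T'$ by three kinds of \emph{moves}. Each group turns into a node of $T'$ of the same rank.

\begin{description}
\item[Start.] Substitute the diagrams of ranks $h,\dots,h-5$ into one another. The result is one group of rank $h-1$.
\item[Advance] a group of rank $t\ge 8$. Substitute the diagrams of its sockets, so that the sockets become nodes $v$ of rank $t-6$, with weights $m(v)/B^2$. Apply the Splitting Lemma with $\mu=B^{t-6}$ and $U=B^{t-1}/6$. The group becomes a node of $T'$ with diagram $P$. Its children are the $\Gamma_i$, which are groups of rank $t-1$.
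\item[Finish] a group of rank $7$. Its sockets are leaves of $T$. Substitute their diagrams, apply Lemma~\ref{lem:kernel}, and give each vertex weight $1$. Then, for $t=7,\dots,3$, apply the Splitting Lemma with $\mu=3$ and $U=B^{t-1}/2$ to each current diagram. Each $P$ becomes a node of rank $t$, and the $\Gamma_i$ are the current diagrams of rank $t-1$. Those of rank $2$ become leaves.
\end{description}

For a group or current diagram $\Gamma$ of rank $t$, put $\hat\omega(\Gamma)=\max\{\omega(\Gamma),B^{t-1}\}$ and $c_t=1+2t/L$. A node of rank $t\ge 7$ gets mass $3c_t\hat\omega(\Gamma)$, where $\Gamma$ is its group. A node of rank $t\le 6$ gets mass $c_t\hat\omega(\Gamma)$, where $\Gamma$ is its current diagram. In particular, the mass of a node is known as soon as its parent has been built.

\begin{lemma}[Shrinking Lemma]\label{lem:phase}
Suppose that $8\le h\le L/2$, that every diagram of $T$ has at most $H$ outer rings, and that $H+6h\le L^2$. Then $T'$ is a hierarchy of height $h-1$. Its diagrams and all groups have at most $H+6h$ outer rings, and all groups have at most $B^9$ hairpins. The graph of $T'$ arises from that of $T$ by applying Lemma~\ref{lem:kernel} to vertex-disjoint parts.
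\end{lemma}
\begin{proof}
The first group has one empty outer ring, no hairpins, and weight at most $B^{h-2}\le B^{h-1}/6$. Every later diagram results from at most $h$ splits, so Lemma~\ref{lem:split}(c) gives the bound on outer rings. We show by induction from the root that every split at rank $t$ satisfies
\begin{equation}\label{eq:err}
\mu\sqrt N=O(LB^{t-3/2}).
\end{equation}
Since $\sqrt B\ge L^5$, this quantity is $o(U)$. Lemma~\ref{lem:split}(b) then gives $\omega(\Gamma_i)\le U$, which is the weight bound needed at the next rank.

In an advance move, substitution does not increase $\omega$. The new sockets have total mass at most $B^{t+2}$, and each has mass between $B^{t-7}$ and $\mu=B^{t-6}$. So there are at most $B^9$ of them, and each has at most $\mu$ points. Also $b(\Gamma)/\mu\le B^6$. As long as the groups have at most $B^9$ hairpins, we may take $N=O(L^2B^9)$, which gives~\eqref{eq:err}. By Lemma~\ref{lem:split}(d), at most $h$ such moves create $O(L^2B^{9/2})\le B^9$ hairpins, so this condition persists.

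In a finish move, the compressed diagram has weight at most $3b(\Gamma)\le3\omega(\Gamma)\le B^7/2$. A current diagram of rank $t$ has at most $B^t$ vertices and terminals, so $N=O(B^t)$. This gives~\eqref{eq:err}, because $t/2\le t-3/2$ for $t\ge3$.

We turn to the masses. The weight bounds and $1\le c_t\le2$ show that a node of rank $t$ has mass in $[B^{t-1},B^t]$, and that this mass is at least its number of terminals. A split of $\Gamma$ at rank $t$ has $q=O(L^2\hat\omega(\Gamma)/B^{t-1})$ pieces. By Lemma~\ref{lem:split}(b) and~\eqref{eq:err},
\[
\sum_i\hat\omega(\Gamma_i)\le\omega(\Gamma)+q\cdot O(LB^{t-3/2}+B^{t-2})
\le\Bigl(1+O\bigl(L^3/\sqrt B\bigr)\Bigr)\hat\omega(\Gamma)\le\Bigl(1+\frac1L\Bigr)\hat\omega(\Gamma).
\]
As $(1+1/L)c_{t-1}\le c_t$, the masses of the children sum to at most the mass of the parent. At rank $7$, the factor $3$ in the parent's mass covers the change of weight caused by compression.

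The other conditions of Definition~\ref{def:hier} hold by construction. Finally, substitution and splitting leave the represented graph unchanged, and each leaf of $T$ is a socket of exactly one group of rank $7$.
\end{proof}

\section{Parallel algorithms for embedded planar graphs}\label{sec:alg}

Let $J=h_0-7$. For $j=0,\dots,J-1$, phase $j$ turns $T_j$ into $T_{j+1}$. Lemma~\ref{lem:phase} applies each time, since $1+6h_0^2\le L^2$. The hierarchy $T_J$ has height $7$. One \emph{final move} performs all of its substitutions and applies Lemma~\ref{lem:kernel}, which removes every remaining vertex. The reported edges then form the MSF of $G_0$, and from each vertex at most $J$ pointers lead to the label of its component. It remains to carry out this process quickly.

\subsection{Pipelining the phases}

We keep the whole state in one rooted tree, initially $T_0$. The children of a group are its sockets. The \emph{layer} of a node is its depth. A node of $T_j$, or the group that becomes it, is \emph{named} by $j$ and the child indices on its path from the root of $T_j$. Names have $O(h_0\log B)=O(\log n)$ bits. So do masses, which are rationals with the common denominator $(LB^2)^J$.

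The \emph{record} of a node consists of its name, its diagram, and the names and masses of its children. Put $\Lambda=B^{10}=L^{O(1)}$. By Lemmas~\ref{lem:size} and~\ref{lem:phase}, a node has at most $\Lambda$ children and its record has at most $\Lambda$ bits.

The schedule is as follows. Each move is made at all nodes of its top layer simultaneously.
\begin{itemize}
\item At step $7j+1$, phase $j$ starts on layers $5j,\dots,5j+5$. It puts its first group in layer $5j+5$ and leaves a path of dummy nodes in the other five layers. The top one keeps its old name, and the others are named by their layers.
\item At step $7j+1+i$, for $1\le i<J-j$, the groups of phase $j$ have rank $h_0-j-i$ and lie in layer $5j+4+i$. They advance, which rewrites this layer and the next.
\item For $i=J-j$, that is, at step $6j+J+1$, the groups have rank $7$. They finish, which writes the six layers that begin with layer $4j+J+4$.
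\item At step $7J+1$, the final move acts on layers $5J,\dots,5J+5$.
\end{itemize}

This schedule is consistent. Consider step $7(j+1)+1+i$ with $i\ge0$. Phase $j+1$ reads no layer beyond $5j+10+i$. Phase $j$ has either finished, or has completed $T_{j+1}$ down to that layer and is working strictly below it. Moreover, each phase finishes after the preceding one, so the layers that a finish move adds are free. Hence simultaneous moves use disjoint layers, and the outcome is the same as if the phases ran one by one.

There are $O(h_0)$ steps and $O(h_0)$ layers. The nodes of a layer (if they are not dummies) are, or will become, nodes of one rank in one hierarchy, so there are at most $B^{h_0}$ of them. The state therefore has size $\OO(n)$ at all times.

A move at a node $u$ acts on an interval of at most six layers. It is a simple function of the records of $u$ and its descendants in that interval. It preserves the name of $u$ and the set of descendants of $u$ in the layer just below the interval. No record outside the interval changes. These facts yield the next lemma.

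A \emph{window} is the set of records in an interval $[a,a')$ of layers. Its \emph{parts} are the sets of records with a common ancestor in layer $a$.

\begin{lemma}[Locality]\label{lem:local}
Run the following on each part of a window separately, for $i=1,\dots,w$. Perform those moves of the next step that lie within layers $[a+6(i-1),a'-6(i-1))$, and discard the records outside $[a+6i,a'-6i)$. Then every move performed agrees with the true process. At the end, each true record in layers $[a+6w,a'-6w)$ lies in exactly one part, together with its descendants in these layers.
\end{lemma}
\begin{proof}
Use induction on $i$. By the induction hypothesis, each move performed finds all of its input, correctly, in one part. Its output stays in that part and has the same descendants below the move. A move that meets the new range lies within the old range, since it has at most six layers. So no move that affects the new range is omitted.
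\end{proof}

To treat the top of the tree like the rest, we add above the root a path of dummy nodes with negative layer numbers. These nodes never change.

\subsection{The MPC algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:mpc}]
Choose $c$ so that $\cS\ge\Lambda^{80}$, and let $w=\lfloor(\log_\Lambda\cS)/80\rfloor$. Divide the steps into \emph{stages} of $w$ steps, and the layers into \emph{bands} of $12w$ layers. There are $O(1+h_0/w)=O(\log_{\cS}n)$ stages. We first use virtual machines that are addressed by $O(\log n)$-bit strings.

For each node $u$ in the top layer of a band, the machine named $u$ stores a \emph{packet} with the records of $u$ and its descendants in that band. The initial packets are formed by Lemma~\ref{lem:init} and sorting.

In a stage, machine $u$ follows child names to fetch the packets below it in the next two bands. Each packet is requested at most twice. The machine now holds one part of a window of $36w$ layers, which has at most $\Lambda^{36w+1}\le\sqrt{\cS}$ bits. It simulates $w$ steps by Lemma~\ref{lem:local} and sends the new packets of the middle band to their machines. Thus a stage takes $O(1)$ rounds.

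Only the finish moves and the final move produce output. Those of one stage lie within $6w$ consecutive layers. They are therefore all performed in the window whose middle band contains the first of these layers. The machines of that window report the MSF edges. A vertex of the graph stays in one part of this window throughout the stage. So each of these machines can also follow the pointers created in the stage, and remember for each removed vertex either a label or a vertex that survives the stage.

To find all labels, give each vertex a virtual machine and go through the stages in reverse order. Each machine that remembered pointers in a stage reads the labels of its surviving vertices and writes the labels of its removed vertices. At most one machine accesses a vertex per stage, so this also takes $O(1)$ rounds per stage.

With polynomial total memory, every virtual machine can be a real one, and the algorithm is deterministic. For near-linear memory, note that in each round a virtual machine stores and communicates $\OO(\sqrt{\cS})$ words, and that the total over all of them is at most some $M=\OO(n)$. Map the virtual machines to $\lceil M/\cS\rceil$ real machines by an $O(\log n)$-wise independent hash function, whose seed is broadcast once. The virtual computation does not depend on this function. By the Chernoff bound for limited independence, with high probability every real machine has load $O(\cS)$ in every round.
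\end{proof}

\subsection{Circuits of unbounded fan-in}

\begin{proof}[Proof of Theorem~\ref{thm:ac}]
Represent the state by a table that is indexed by all $n^{O(1)}$ possible names. A lookup in this table takes constant depth. To simulate a step, each name gathers the input of its move by $O(1)$ rounds of parallel lookups and applies the constant-depth circuit of Lemma~\ref{lem:simple}. Each entry of the next table then selects its new record with one OR over all moves, or keeps its old record if no move acts on its layer.

There are $O(h_0)=O(\log n/\log\log n)$ steps. Following the pointers to the labels takes $J+1$ further lookups, and the primitives that build $T_0$ fit in the same depth.
\end{proof}

\subsection{Circuits of fan-in two}

\begin{proof}[Proof of Theorem~\ref{thm:nc}]
For each power of two $w$ we build a circuit $C_w$, with the starting step and the layer numbers fixed in advance. Its input is one part of a window of $24w$ layers. This is a list of at most $\Lambda^{24w}$ records, each annotated with the names of its ancestors in the window. The circuit simulates $w$ steps as in Lemma~\ref{lem:local}. It returns the records of the middle $12w$ layers, annotated with their ancestors in those layers. By Lemma~\ref{lem:simple}, $C_1$ needs depth $O(\log^2\Lambda)$ and size $\Lambda^{O(1)}$.

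For $w>1$, number the layers of the window from $0$. For each $a\in\{0,3w,\dots,12w\}$ and each node in layer $a$, use the annotations to extract its descendants in layers $[a,a+12w)$. Apply $C_{w/2}$ to all of these lists in parallel. The outputs cover the overlapping ranges $[a+3w,a+9w)$, so together they give layers $[3w,21w)$ after $w/2$ steps. Remove duplicates, and complete the lists of ancestors by $O(1)$ lookups across the overlaps. Then repeat with $a\in\{3w,6w,9w\}$ to obtain layers $[6w,18w)$ after $w$ steps.

Apart from the recursive calls, we only search, filter, and sort lists of $\Lambda^{O(w)}$ bits. This takes depth $O(w\log\Lambda)$. So the depth $d(w)$ and size $s(w)$ satisfy
\[
d(w)\le2d(w/2)+O(w\log\Lambda),\qquad s(w)\le\Lambda^{O(w)}s(w/2).
\]
It follows that $d(w)=O(w\log\Lambda\,(\log w+\log\Lambda))$ and $s(w)=\Lambda^{O(w)}$.

Choose $w=O(h_0)$ large enough to cover all steps, and pad the tree so that every layer used by the process lies in the middle range. Since $h_0\log\Lambda=O(\log n)$ and $\log\Lambda=O(\log\log n)$, the size is polynomial and the depth is $O(\log n\log\log n)$.

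Every move is performed by some copy of $C_1$, and these copies perform only true moves. We can therefore collect the reported edges, pointers, and labels in depth $O(\log n)$. Finally, we resolve the pointers by $O(\log J)=O(\log\log n)$ rounds of pointer doubling, each of depth $O(\log n)$.
\end{proof}

\section{Open questions}\label{sec:open}

\begin{description}
\item[1. Logarithmic depth.] Is undirected grid graph reachability in $\mathsf{NC}^1$? Our circuits spend depth $O(\log n)$ on moving data at each of $O(\log\log n)$ scales, and we do not know how to share this cost among the scales.
\item[2. Linear memory.] Can $O(\log_{\cS}n)$ rounds be achieved deterministically with $O(n)$ total memory?
\item[3. Distances and directed graphs.] Do shortest paths or directed reachability in embedded planar graphs have circuits of depth $o(\log^2n)$? The only part of our algorithm that depends on the problem is Lemma~\ref{lem:kernel}, but the method needs a planar replacement whose size is close to that of the boundary.
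\end{description}

\begin{thebibliography}{99}\small
\bibitem{AHT06} I. Agol, J. Hass, W. Thurston. The computational complexity of knot genus and spanning area. \emph{Trans. AMS}, 2006.
\bibitem{ABCDR09} E. Allender, D. A. M. Barrington, T. Chakraborty, S. Datta, S. Roy. Planar and grid graph reachability problems. \emph{Theory Comput. Syst.}, 2009.
\bibitem{ACDM19} E. Allender, A. Chauhan, S. Datta, A. Mukherjee. Planarity, exclusivity, and unambiguity. ECCC TR19-039, 2019.
\bibitem{ANOY14} A. Andoni, A. Nikolov, K. Onak, G. Yaroslavtsev. Parallel algorithms for geometric graph problems. \emph{STOC}, 2014.
\bibitem{BH89} P. Beame, J. H\aa stad. Optimal bounds for decision problems on the CRCW PRAM. \emph{J. ACM}, 1989.
\bibitem{BK78} M. Blum, D. Kozen. On the power of the compass. \emph{FOCS}, 1978.
\bibitem{CSV84} A. Chandra, L. Stockmeyer, U. Vishkin. Constant depth reducibility. \emph{SIAM J. Comput.}, 1984.
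\bibitem{CZ24} Y.-J. Chang, D. W. Zheng. Fully scalable massively parallel algorithms for embedded planar graphs. \emph{SODA}, 2024. arXiv:2304.07441.
\bibitem{Col88} R. Cole. Parallel merge sort. \emph{SIAM J. Comput.}, 1988.
\bibitem{EGIS96} D. Eppstein, Z. Galil, G. Italiano, T. Spencer. Separator based sparsification I. \emph{JCSS}, 1996.
\bibitem{GWZ25} J. Gan, A. Wirth, Z. Zhang. $O(1)$-round MPC algorithms for multi-dimensional grid graph connectivity, EMST and DBSCAN. arXiv:2501.12044.
\bibitem{Goo97} M. Goodrich. Randomized fully-scalable BSP techniques for multi-searching and convex hull construction. \emph{SODA}, 1997.
\bibitem{GSZ11} M. Goodrich, N. Sitchinava, Q. Zhang. Sorting, searching, and simulation in the MapReduce framework. \emph{ISAAC}, 2011.
\bibitem{Has86} J. H\aa stad. Almost optimal lower bounds for small depth circuits. \emph{STOC}, 1986.
\bibitem{HT23} J. Holm, J. T\v{e}tek. Massively parallel computation on embedded planar graphs. \emph{SODA}, 2023.
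\bibitem{Imm88} N. Immerman. Nondeterministic space is closed under complementation. \emph{SIAM J. Comput.}, 1988.
\bibitem{KW90} M. Karchmer, A. Wigderson. Monotone circuits for connectivity require super-logarithmic depth. \emph{SIAM J. Discrete Math.}, 1990.
\bibitem{KSV10} H. Karloff, S. Suri, S. Vassilvitskii. A model of computation for MapReduce. \emph{SODA}, 2010.
\bibitem{LT79} R. Lipton, R. Tarjan. A separator theorem for planar graphs. \emph{SIAM J. Appl. Math.}, 1979.
\bibitem{Mil86} G. Miller. Finding small simple cycle separators for 2-connected planar graphs. \emph{JCSS}, 1986.
\bibitem{MP69} M. Minsky, S. Papert. \emph{Perceptrons}. MIT Press, 1969.
\bibitem{Nep70} V. Nepomnja\v{s}\v{c}i\u{\i}. Rudimentary predicates and Turing calculations. \emph{Soviet Math. Dokl.}, 1970.
\bibitem{OS26} E. Oh, H. Shin. Constant-round massively parallel algorithms for approximate MSTs in metric spaces. arXiv:2611.06092.
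\bibitem{PVW83} W. Paul, U. Vishkin, H. Wagener. Parallel dictionaries on 2-3 trees. \emph{ICALP}, 1983.
\bibitem{Pre81} F. Preparata. A new approach to planar point location. \emph{SIAM J. Comput.}, 1981.
\bibitem{RVW18} T. Roughgarden, S. Vassilvitskii, J. Wang. Shuffles and circuits (on lower bounds for modern parallel computation). \emph{J. ACM}, 2018.
\bibitem{SV82} Y. Shiloach, U. Vishkin. An $O(\log n)$ parallel connectivity algorithm. \emph{J. Algorithms}, 1982.
\bibitem{Sze88} R. Szelepcs\'enyi. The method of forced enumeration for nondeterministic automata. \emph{Acta Inform.}, 1988.
\end{thebibliography}
\end{document}
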